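\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\edp}{\textup{\textsc{MaxEDP}}\xspace}
\newcommand{\ndp}{\textup{\textsc{MaxNDP}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Routing Disjoint Paths in Bounded Sim-Width Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Maximum Node Disjoint Paths problem (\ndp) asks to connect as many of the given terminal pairs as possible by paths that respect the node capacities of a graph. Ene, Mnich, Pilipczuk, and Risteski proved that its multicommodity flow relaxation has integrality gap $O(r^3)$ on graphs of pathwidth $r$, and that the edge-capacitated version has gap $O(r^3)$ on graphs of treewidth $r$.

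We show that small separators are not needed for such a bound. On graphs of sim-width $w$ with arbitrary node capacities, the gap for \ndp is at most $w\cdot 2^{O(\sqrt{\log 2w})}=w^{1+o(1)}$, and the exponent $1$ is optimal. Sim-width is at most treewidth plus one, and it is also bounded on many dense classes. The theorem therefore contains both earlier bounds, and it gives constant-factor approximations on cocomparability graphs and on graphs of bounded clique-width or bounded tree-independence number.
\end{abstract}

\section{Introduction}

This paper concerns the following routing problem. An undirected graph $G$ with capacities is given, together with terminal pairs $(s_1,t_1),\dots,(s_k,t_k)$, and as many pairs as possible are to be joined by paths without exceeding any capacity. The problem is called Maximum Node Disjoint Paths (\ndp) if the capacities are on the vertices, and Maximum Edge Disjoint Paths (\edp) if they are on the edges. The second problem reduces to the first by placing a vertex in the middle of each edge.

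The usual approach to both problems is to round the multicommodity flow relaxation. On $n$-vertex graphs its integrality gap is $O(\sqrt n)$~\cite{CKS06,KS}, and grids show that this is tight~\cite{GVY}. One is thus led to ask which structure in $G$ makes the gap independent of $n$ and $k$.

Earlier work answers this question in terms of treewidth. Chekuri, Khanna, and Shepherd~\cite{CKS09} gave an $O(r\log r\log n)$ bound for graphs of treewidth $r$ and asked whether the truth is $\Theta(r)$. For \edp, Chekuri, Naves, and Shepherd~\cite{CNS} obtained $O(r\cdot3^r)$. Ene, Mnich, Pilipczuk, and Risteski~\cite{EMPR} lowered this to $O(r^3)$ and proved the same bound for \ndp on graphs of pathwidth $r$. These are the best published bounds independent of $n$ and $k$ that we know of. Their proofs send flow to a separator with at most $r+1$ vertices and then route pairs through the separator vertex that receives the most flow.

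We replace small separators by cuts that have no large induced matching. The corresponding width parameter is the \emph{sim-width} of Kang, Kwon, Str{\o}mme, and Telle~\cite{KKST}. It is at most treewidth plus one. It is also at most each of rank-width, mim-width, and tree-independence number~\cite{BKR,KKST}.

\begin{theorem}\label{thm:main}
Let $w\ge1$. On node-capacitated graphs of sim-width at most $w$, the flow relaxation for \ndp has integrality gap at most $w\cdot2^{O(\sqrt{\log 2w})}$. If a branch decomposition of sim-width at most $w$ is given, a fractional solution can be rounded with this loss in time $N^{O(w)}$, where $N$ is the input size.
\end{theorem}

Grids give a lower bound of $\Omega(w)$, so the worst-case gap is $w^{1+o(1)}$. We do not prove an $O(w)$ upper bound; Remark~\ref{rem:loss} locates the remaining loss.

Deciding whether all pairs can be routed is NP-complete on interval graphs~\cite{NS} and on graphs of bounded clique-width~\cite{GW}. Both are covered by the following consequence, for which no decomposition has to be supplied.

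\begin{corollary}\label{cor:classes}
\ndp with arbitrary node capacities has a polynomial-time constant-factor approximation on cocomparability graphs, on every class of bounded clique-width, and on every class of bounded tree-independence number.
\end{corollary}

For tree decompositions the degree of the polynomial in the running time does not depend on the width. Hence the algorithmic statements of the two routing theorems in~\cite{EMPR} are special cases as well.

\begin{corollary}\label{cor:tw}
Given a tree decomposition of width $r\ge1$, a fractional solution for \edp or \ndp can be rounded in polynomial time with a loss of $r\cdot 2^{O(\sqrt{\log 2r})}$.
\end{corollary}

The proof keeps the dichotomy of~\cite{CNS,EMPR}: either the terminals below a node of the decomposition can reach the cut at that node, or they can be split off cheaply. Two further ideas are needed. First, when the routes to the cut collide with flow paths that remain outside, we continue along those paths. If the outside paths contain a large induced matching across the cut, then splitting reduces the width substantially. If they do not, then the extended routes form a new instance of much smaller width. Second, no single vertex need receive much flow. We instead find an expanding subgraph among the ends of the edges across the cut and join the pairs inside it.

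\smallskip\noindent\textbf{Paper organization.}
Sect.~\ref{sec:prelim} fixes notation and removes the capacities. Sect.~\ref{sec:alg} proves Theorem~\ref{thm:main} from a routing statement, which is established in Sect.~\ref{sec:flat}. The corollaries and the lower bound appear in Sect.~\ref{sec:other}.

\section{Preliminaries}\label{sec:prelim}

\textbf{Branch decompositions.}
Two vertex sets \emph{touch} if they intersect or are joined by an edge. We regard an edge as the set of its two ends. For an edge set $F$, let $\im(F)$ be the largest number of pairwise non-touching edges in $F$, that is, the size of a largest induced matching of $G$ contained in $F$.

A \emph{branch decomposition} of $G$ is a rooted tree with leaf set $V(G)$ in which every node has at most two children. We assume that the root has exactly one child. We write $s\preceq t$ if $s$ is a descendant of $t$, and $s\prec t$ if also $s\neq t$. Let $V_t$ be the set of leaves $v\preceq t$. If $V_s\cap V_t\ne\emptyset$, then $s$ and $t$ are comparable. An edge \emph{crosses} $t$ if exactly one of its ends is in $V_t$. The \emph{sim-width} of the decomposition is the maximum of $\im(F)$ over all sets $F$ of edges that cross a common node. The sim-width of $G$ is the minimum over all decompositions.

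\begin{definition}[Gauge]
A \emph{gauge of width $w$} assigns a number $\rho_t(F)$ to every node $t$ and every set $F$ of edges crossing $t$, so that $\rho_t$ is monotone, $\im(F)\le\rho_t(F)\le w$, and
\[
\rho_t(F\cup F')\ge\rho_t(F)+\rho_t(F')\quad\text{if no edge of $F$ touches an edge of $F'$.}
\]
\end{definition}

For a decomposition of sim-width at most $w$, the choice $\rho_t=\im$ is a gauge of width $w$. It can be evaluated by exhaustive search in time $n^{O(w)}$. Below, ``polynomial time'' counts one evaluation of the gauge as one step. Logarithms are to base $2$.

\medskip\noindent\textbf{Multicommodity flow relaxation.}
Each vertex has a positive integer capacity $\mathrm{cap}(v)$. A fractional solution gives a value $f(P)\ge0$ to each path $P$ joining a pair. The paths of one pair have total value at most $1$, and the paths containing $v$ have total value at most $\mathrm{cap}(v)$. The value of the solution is $|f|=\sum_P f(P)$. An optimal solution with polynomial support can be computed in polynomial time.

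\medskip\noindent\textbf{Reduction to unit capacities.}
If $0<|f|<1$ we route a single pair, so assume $|f|\ge1$. Let $\kappa$ be twice the size of the support of $f$, and take $\lfloor\kappa f(P)\rfloor$ copies of each path $P$. This gives at least $\kappa|f|/2$ paths, and $v$ lies on at most $\kappa\min\{\mathrm{cap}(v),k\}$ of them.

Replace each vertex $v$ by a clique of $\min\{\mathrm{cap}(v),k\}$ copies, and join all copies of adjacent vertices. For every pair $(s_i,t_i)$ add two new terminals, one adjacent to the copies of $s_i$ and one to the copies of $t_i$. Extend the paths to the new terminals, and distribute the paths through $v$ evenly over its copies. Every vertex now lies on at most $\kappa$ paths. Vertex-disjoint paths between the new terminal pairs project to a feasible routing in the original graph.

In the decomposition, replace the leaf $v$ by a binary tree whose leaves are the copies of $v$ and the new terminals attached to them. An induced matching crossing an old node uses at most one copy of each vertex, so it projects to an induced matching of the same size. Every edge crossing a node inside the new tree of $v$ has an end in the clique of $v$. Thus the sim-width is still at most $w$.

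From now on $G$ has unit capacities and pairwise distinct terminals, $\kappa$ is fixed, and we have a multiset of $m_0\ge\kappa|f|/2$ paths joining pairs, with at most $\kappa$ through any vertex.

\section{Algorithm for \ndp in Bounded Sim-Width Graphs}\label{sec:alg}

The algorithm attaches pieces of other paths to a flow path. We record the result as follows.

\begin{definition}[Bundle]
A \emph{bundle} $A$ consists of an \emph{inner set} $I(A)\subseteq V(G)$, an \emph{extra set} $X(A)\subseteq V(G)$, a \emph{key edge}, a non-root node $t(A)$ called its \emph{anchor}, and a set $D(A)$ of \emph{arcs}. Its \emph{body} is $B(A)=I(A)\cup X(A)$. We require that
\begin{itemize}
\item $I(A)\subseteq V_{t(A)}$, and $G[I(A)]$ contains a path joining a terminal pair;
\item $G[B(A)]$ is connected and contains the key edge;
\item every arc is an oriented edge of $G[B(A)]$ with its tail in $I(A)$.
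\end{itemize}
A \emph{$c$-family} is a multiset of bundles in which each extra set has at most $c$ vertices and each vertex lies in at most $\kappa$ bodies.
\end{definition}

\begin{definition}[Flat family]
A family is \emph{$d$-flat} if it is partitioned into classes so that bundles in different classes have disjoint inner sets, and the set $F$ of key edges of each class satisfies $\im(F)\le d$.
\end{definition}

Our building block is the following statement, proved in Sect.~\ref{sec:flat}.

\begin{proposition}\label{prop:flat}
Given a $d$-flat $c$-family of $m\ge1$ bundles, one can route
$\Omega\bigl(m/(\kappa\, d\,(c+1)^3\log^3 2d)\bigr)$
pairs on vertex-disjoint paths in polynomial time.
\end{proposition}

An arc \emph{leaves} $V_s$ if its tail is in $V_s$ and its head is not. For a family $\cA$ and a node $s$, consider the arcs that leave $V_s$ and belong to bundles $A\in\cA$ with $t(A)\succ s$. Let $\lambda_s(\cA)$ be the value of $\rho_s$ on their underlying edges.

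\begin{definition}[System]
A \emph{$(d,c)$-system} is a $c$-family partitioned into classes with the following properties.
\begin{enumerate}
\item[(S1)] Bundles in different classes have disjoint inner sets.
\item[(S2)] If $A,A'$ are in the same class and $s=t(A)\prec t(A')$, then $D(A')$ contains a directed path from every vertex of $I(A')\cap V_s$ to a vertex outside $V_s$.
\item[(S3)] If $s$ is the anchor of a bundle in a class $\cC$, then $\lambda_s(\cC)\le d$, and the set $F$ of key edges of the bundles of $\cC$ anchored at $s$ satisfies $\im(F)\le d$.
\end{enumerate}
\end{definition}

Properties (S2) and (S3) are preserved when bundles are deleted or classes are split. A nonempty system has $d\ge1$. The main step either makes a system flat or divides its width by $M$.

\begin{theorem}\label{thm:step}
Given a $(d,c)$-system of $m\ge1$ bundles and an integer $M\ge2$, one can find in time polynomial in $M$ and the input size either a $2d$-flat $(c+3)$-family or a $(d/M,c+3)$-system, in both cases with at least $m/(128M)$ bundles.
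\end{theorem}

Put $\eps=1/(16M)$. We run at most $2M$ \emph{rounds}. A round discards some bundles and refines the classes. It also creates new bundles, called \emph{candidates}, which are kept apart from the system and forgotten if another round follows.

Within a round, each class $\cC$ is treated separately. Initially all its bundles are \emph{live}, and we perform \emph{steps} until none is live.

\medskip\noindent\textbf{Tight antichains.}
Let $S$ be an antichain of nodes, and let $\cF(S)$ consist of the live bundles anchored at or below a node of $S$. Define a bipartite graph $\Gamma(S)$ with a copy of $\cF(S)$ on the left and a copy of all live bundles on the right. Let $A\in\cF(S)$, and let $s\in S$ be the node with $t(A)\preceq s$. Join $A$ on the left to $A'$ on the right if
\begin{enumerate}
\item[(i)] $A'=A$ and $t(A)=s$, or
\item[(ii)] $t(A')\succ s$ and $B(A)$ touches an arc of $A'$ whose tail is in $V_s$.
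\end{enumerate}
In case (ii) we have $A'\notin\cF(S)$. Hence no bundle occurs in two edges of a matching of $\Gamma(S)$.

Call $S$ \emph{tight} if $\cF(S)\neq\emptyset$ and every matching of $\Gamma(S)$ has at most $\eps|\cF(S)|$ edges. For tight $S$, let $Z$ be the set of bundles occurring in a minimum vertex cover of $\Gamma(S)$. By K\H{o}nig's theorem, $|Z|\le\eps|\cF(S)|$. Put
\[
\cU=\cF(S)\setminus Z,\qquad \cR=\{\text{live bundles}\}\setminus(\cF(S)\cup Z).
\]
A bundle $A\in\cU$ is \emph{narrow} if $\lambda_{t(A)}(\cR)\le d/M$, and \emph{wide} otherwise. Let $S'$ be the set of topmost anchors of narrow bundles. By (i), every live bundle anchored at a node of $S$ is in $Z$. Thus every node of $S'$ is strictly below a node of $S$.

\medskip\noindent\textbf{One step.}
The antichain consisting of the root is tight, since its graph has no edges. Start with it, and replace $S$ by $S'$ for as long as $S'$ is tight. This terminates because the nodes move down the tree. From here on, $S,Z,\cU,\cR,S'$ and the words narrow and wide refer to the final choice. Take a maximum matching of $\Gamma(S')$. Since $S'$ is empty or not tight, its size is at least
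\begin{equation}\label{eq:narrow}
\eps|\cF(S')|\ \ge\ \eps\cdot|\{A\in\cU: A\text{ is narrow}\}|.
\end{equation}

Each edge $AA'$ of this matching gives one candidate, anchored at the node $s\in S'$ with $t(A)\preceq s$. We call $A$ its \emph{base}. In case (i) the candidate is a copy of $A$. In case (ii), let $(u,v)$ be an arc of $A'$ that touches $B(A)$ and has $u\in V_s$. The node $s$ is an anchor in $\cC$, so (S2) gives a directed path in $D(A')$ from $u$ whose last vertex is its only vertex outside $V_s$. To \emph{append} such a path to a bundle means the following: add its arcs to the arc set, its last vertex to the extra set, and its other vertices to the inner set, and make its last edge the key edge. The candidate is obtained from a copy of $A$ by appending this path, adding $v$ to the extra set, and moving the anchor to $s$. Its body is connected, so it is a bundle.

Let $\cR'$ consist of the bundles of $\cR$ that do not occur in the matching. Greedily pair the candidates of this step with distinct bundles of $\cR'$, where a pair must have intersecting inner sets, until no further pair can be formed. The paired candidates are \emph{long}, and the others are \emph{short}.

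Suppose a candidate anchored at $s$ is paired with $A''$, and let $u\in V_s$ be a common inner vertex. Then $t(A'')$ is comparable with $s$, and $A''\notin\cF(S)$, so $t(A'')\succ s$. By (S2), $D(A'')$ contains a directed path from $u$ whose last vertex is its only vertex outside $V_s$. Append it to the candidate.

Finally, declare $\cU$ to be a class for the next round. Only the unpaired bundles of $\cR'$ stay live. As $\cF(S)\neq\emptyset$, the number of live bundles decreases.

\medskip
Every bundle used to build a candidate stops being live. So in one round each bundle contributes to at most one candidate. The body and the inner set of a candidate lie in the union of the bodies and of the inner sets, respectively, of its contributors. Its extra set has at most three more vertices than that of its base. Hence the candidates of a round form a $(c+3)$-family, and candidates arising from different classes have disjoint inner sets.

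\begin{lemma}\label{lem:split}
In every step, the inner sets of bundles in $\cU$ are disjoint from those of bundles in $\cR$. Moreover, $\lambda_s(\cU)+\lambda_s(\cR)\le\lambda_s(\cC)$ for every node $s$.
\end{lemma}
\begin{proof}
Let $A\in\cU$ and $A'\in\cR$, and let $t\in S$ satisfy $t(A)\preceq t$. Neither bundle is in $Z$, so $AA'$ is not an edge of $\Gamma(S)$. If $t(A')$ is comparable with $t$, then $t(A')\succ t$, because $A'\notin\cF(S)$.

Suppose $u\in I(A)\cap I(A')$. Then $t(A')\succ t\succeq t(A)$, and by (S2) the vertex $u\in V_t$ is the tail of an arc of $A'$. Thus (ii) holds, a contradiction.

Now suppose that $A$ and $A'$ are anchored strictly above $s$ and have touching arcs that leave $V_s$. Both $t$ and $t(A')$ are ancestors of $s$, so $t(A')\succ t$. The arc of $A'$ has its tail in $V_s\subseteq V_t$, and again (ii) holds. Hence the edge sets defining $\lambda_s(\cU)$ and $\lambda_s(\cR)$ do not touch, and the inequality follows from the definition of a gauge.
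\end{proof}

Classes formed from $\cC$ in later steps are subsets of $\cR$. Therefore the new classes satisfy (S1), and the next round again starts with a $(d,c)$-system.

\begin{lemma}\label{lem:short}
The short candidates of a round form a $2d$-flat family.
\end{lemma}
\begin{proof}
Put two short candidates in one class if they come from the same step and have the same anchor. Distinct anchors of one step are incomparable, so their candidates have disjoint inner sets. The greedy pairing is maximal, so the inner set of a short candidate avoids the inner sets of all bundles that stay live. It therefore avoids the inner sets of all later candidates from the same class $\cC$.

The key edge of a short candidate anchored at $s$ is either the key edge of a bundle of $\cC$ anchored at $s$, or one of the edges defining $\lambda_s(\cC)$. By (S3), an induced matching contains at most $d$ edges of each kind.
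\end{proof}

\begin{lemma}\label{lem:long}
The long candidates of a round, grouped by the class from which they arise, form a $(d/M,c+3)$-system.
\end{lemma}
\begin{proof}
We have already noted (S1). Fix a class $\cC$ and a step that creates a long candidate anchored at $s$, and let $\cR$ be the set defined in that step. Then $s$ is the anchor of a narrow bundle, so $\lambda_s(\cR)\le d/M$.

A step creates a candidate at a node only if some live bundle is anchored there. After that step, no live bundle is anchored at or below this node. Consequently, all candidates from $\cC$ anchored at $s$ are created in the fixed step, and all those anchored strictly above $s$ are created later.

Let $A'$ be a long candidate from $\cC$ with $t(A')\succ s$, and let $A$ be its base. All contributors to $A'$ lie in $\cR$, so none of them is anchored at or below $s$. In particular, each contributor with an inner vertex in $V_s$ is anchored strictly above $s$.

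To check (S2), let $u\in I(A')\cap V_s$. If $u\in I(A)$, then $t(A)\succ s$, and (S2) for $\cC$ gives the required path in $D(A)\subseteq D(A')$. Otherwise $u$ lies on an appended path, which ends outside $V_{t(A')}\supseteq V_s$.

To check (S3), note that every arc of $A'$ leaving $V_s$ is an arc of a contributor that has an inner vertex in $V_s$. Its edge is therefore among those defining $\lambda_s(\cR)$. The same is true of the key edge of a long candidate anchored at $s$, which comes from an arc of its partner in $\cR'$. Both quantities in (S3) are thus at most $\lambda_s(\cR)\le d/M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
If some round creates at least $\eps m/4=m/(64M)$ candidates, return the short or the long ones, whichever are more numerous. Lemmas~\ref{lem:short} and~\ref{lem:long} show that the output is as required.

Suppose that each of the $2M$ rounds creates fewer candidates. A bundle fails to reach the next round only if it lies in some set $Z$, or it lies in $\cR$ and contributes to a candidate. The sets $\cF(S)$ of different steps are disjoint, and a candidate has at most two contributors in $\cR$. So a round loses at most $\eps m+2\cdot\eps m/4\le2\eps m$ bundles, and at least $3m/4$ bundles survive all rounds. By~\eqref{eq:narrow}, fewer than $m/4$ bundles are narrow in any one round. Thus at least $m/2$ bundles are wide in each round, and there are at least $Mm$ pairs of a round and a bundle that is wide in it.

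On the other hand, follow a bundle $A$ through the rounds and consider the value of $\lambda_{t(A)}$ on its current class. This value starts at most $d$, is nonnegative, and never increases. By Lemma~\ref{lem:split}, it drops by more than $d/M$ whenever $A$ is wide. Hence each of the $m$ bundles is wide in fewer than $M$ rounds, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Turn each of the $m_0$ paths $P$ into a bundle with inner set $V(P)$ and empty extra set. Its arcs are both orientations of all edges of $P$. Its anchor is the lowest node $t$ with $V(P)\subseteq V_t$. This node has two children, and the key edge is an edge of $P$ that crosses both of them. Taken as a single class, these bundles form a $(w,0)$-system.

Let $M=2^{\lceil\sqrt{\log 2w}\rceil}$, and apply Theorem~\ref{thm:step} until it returns a flat family. Suppose it returns a system $j$ times first. The last system is nonempty, so $w/M^j\ge1$ and $j\le\sqrt{\log 2w}$. The final family is a $(2w/M^j)$-flat $(3j+3)$-family with at least $m_0/(128M)^{j+1}$ bundles. Proposition~\ref{prop:flat} routes
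\[
\Omega\left(\frac{m_0/\kappa}{w\cdot M\cdot128^{j}\,(3j+4)^3\log^3 4w}\right)\ \ge\ \frac{|f|}{w\cdot2^{O(\sqrt{\log 2w})}}
\]
pairs. Apart from polynomially many evaluations of the gauge, all the work takes polynomial time.
\end{proof}

\begin{remark}\label{rem:loss}
When Theorem~\ref{thm:step} returns a system, the factor $M$ lost in size is recovered in width, but the factor $128$ is not. When it returns a flat family, the factor $M$ is lost too. Balancing $M$ against $128^{\log w/\log M}$ gives the term $2^{O(\sqrt{\log 2w})}$.
\end{remark}

\section{Routing a Flat Family}\label{sec:flat}

We now prove Proposition~\ref{prop:flat}. Sect.~\ref{ssec:fork} sends both terminals of many pairs to a prescribed set $K$, and Sect.~\ref{ssec:dense} finds a set $K$ inside which they can be joined. Sect.~\ref{ssec:details} combines the two while using few extra vertices, since these may be shared between classes.

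\subsection{Routing to a set}\label{ssec:fork}

The next lemma plays the role of the single-sink rounding in~\cite{CKS06} and~\cite[Sect.~4.1]{EMPR}. We need a directed version, which we prove by uncrossing.

Let $H$ be a digraph with pairwise disjoint terminal pairs, and let $K\subseteq V(H)$. A \emph{fork} is a set $Y$ containing a designated pair such that every vertex of $Y$ can reach $K$ within $H[Y]$. An \emph{outlet} of a set $L\subseteq Y$ is a vertex of $L$ that belongs to $K$ or has an out-neighbor in $Y\setminus L$.

\begin{lemma}\label{lem:fork}
Suppose we are given forks with nonnegative weights of total $h$, such that the forks containing any one vertex have weight at most $1$. In polynomial time one can find either
\begin{enumerate}
\item[(a)] at least $h/7$ pairs whose terminals are all joined to $K$ by vertex-disjoint directed paths, or
\item[(b)] at least $h/7$ forks $Y_i$ and pairwise disjoint sets $L_i\subseteq Y_i$, such that $L_i$ contains the pair of $Y_i$ and has at most one outlet.
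\end{enumerate}
\end{lemma}
\begin{proof}
For $F\subseteq V(H)$, let $\partial F$ be the set of vertices of $F$ that are in $K$ or have an out-neighbor outside $F$. The function $|\partial F|$ is submodular. By Menger's theorem, the maximum number of disjoint paths from a set $T$ to $K$ is $\min\{|\partial F|:F\supseteq T\}$. The minimizers are closed under union. Let $\cl(T)$ be the largest one; it can be found by maximum flow computations.

Greedily choose a maximal set of pairs whose terminals can be joined to $K$ by disjoint paths. Let $j$ be their number and $T$ the set of their terminals. If $j\ge h/7$ we have (a), so assume $j<h/7$. Put $F_0=\cl(T)$. Then $|\partial F_0|=2j$, and $|\partial F|\ge2j+1$ for every $F\supsetneq F_0$.

Discard the forks that meet $\partial F_0$, which have weight at most $2j$. Every path from $F_0$ to $K$ meets $\partial F_0$, so the remaining forks avoid $F_0$. To a remaining fork with pair $(s,t)$ assign the set $F=\cl(T\cup\{s,t\})$. Submodularity gives $|\partial(F\cup F_0)|\le|\partial F|$, and so $F\supsetneq F_0$. By the maximality of our set of pairs, $|\partial F|=2j+1$. If two assigned sets $F,F'$ satisfy $F\cap F'\ne F_0$, then submodularity gives $|\partial(F\cup F')|\le2j+1$, whence $F=F\cup F'=F'$. Thus, if $F_1,\dots,F_p$ are the distinct assigned sets, the sets $F_i\setminus F_0$ are pairwise disjoint.

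Let $a_i=|\partial F_0\setminus\partial F_i|$. Since $\partial F_i\cap F_0\subseteq\partial F_0$, we have $|\partial F_i\setminus F_0|=1+a_i$. A vertex of $\partial F_0\setminus\partial F_i$ is not in $K$, so it has an out-neighbor outside $F_0$, and all such out-neighbors are in $F_i$. It is therefore counted for only one $i$, and $\sum_i a_i\le2j$.

Every fork assigned to $F_i$ meets $\partial F_i\setminus F_0$. If $p_0$ is the number of indices with $a_i=0$, then
\[
h\le 2j+\sum_{i=1}^p(1+a_i)\le 2j+p_0+2\sum_{i=1}^p a_i\le6j+p_0 .
\]
So $p_0\ge h/7$. For each index with $a_i=0$, choose a fork $Y_i$ assigned to $F_i$ and put $L_i=Y_i\cap F_i$. Its outlets lie in the one-element set $\partial F_i\setminus F_0$. This is (b).
\end{proof}

\subsection{Linking inside a dense set}\label{ssec:dense}

We use the standard method of finding an expander by maximizing a density that slightly favors small sets; compare Koml\'os and Szemer\'edi~\cite{KoSz}.

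Let $d\ge1$ and $\delta>0$. Let $\pi\colon K_0\to(0,1]$ be a weight function on a vertex set $K_0$ with $\pi(K_0)=4d\delta$. Put $\ell=\lceil\log 4d\rceil\ge2$. For $B\subseteq K\subseteq K_0$, let $N_K[B]$ be the closed neighborhood of $B$ in $G[K]$. Define
\[
Q(K)=\sum_{v\in K}\pi(v)\,\pi(N_K[v]),\qquad
\varphi(x)=\delta x\Bigl(\frac{x}{4d\delta}\Bigr)^{1/\ell}.
\]
A nonempty set $K\subseteq K_0$ is \emph{dense} if $Q(K)\ge\varphi(\pi(K))$. Let $K$ be dense and $x=\pi(K)$. From $Q(K)\le x^2$ and $(4d)^{1/\ell}\le2$ we get $(x/\delta)^{1-1/\ell}\ge1/2$. Hence
\begin{equation}\label{eq:dense}
x\ge\delta/4\qquad\text{and}\qquad\varphi(x)/x\ge\delta/4 .
\end{equation}

\begin{lemma}\label{lem:link}
Let $K$ be dense, and let $1\le h\le\delta/(3000\ell^3)$. Given at most $h$ disjoint pairs of vertices of $K$, one can find in polynomial time either a dense proper subset of $K$, or vertex-disjoint paths in $G[K]$ that join all these pairs and have at most $30\ell^2$ vertices each.
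\end{lemma}
\begin{proof}
The argument examines polynomially many proper subsets of $K$. If one of them is dense we return it, so assume that none is. Let $x=\pi(K)$. Note that $\varphi(y)\le y\varphi(x)/x$ for $0\le y\le x$.

For $v\in K$, the set $K-v$ is not dense, and so
\[
2\pi(v)\,\pi(N_K[v])\ge Q(K)-Q(K-v)\ge\varphi(x)-\varphi(x-\pi(v))\ge\pi(v)\varphi(x)/x .
\]
By~\eqref{eq:dense}, $\pi(N_K[v])\ge\delta/8$.

Next let $B\subseteq K$ have weight $b$ with $0<b\le x/2$, and put $b'=\pi(N_K[B])$. We claim that
\begin{equation}\label{eq:expand}
b'\ge\bigl(1+\tfrac1{3\ell}\bigr)\,b .
\end{equation}
This is clear if $N_K[B]=K$. Otherwise we examine $N_K[B]$ and $K\setminus B$. Any two equal or adjacent vertices of $K$ lie together in one of these sets, so
\[
\varphi(x)\le Q(K)\le\varphi(b')+\varphi(x-b)\le\varphi(b')+(x-b)\varphi(x)/x .
\]
Thus $(b'/b)^{1+1/\ell}\ge(x/b)^{1/\ell}\ge2^{1/\ell}$. This gives $b'/b\ge2^{1/(2\ell)}$, which implies~\eqref{eq:expand}.

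Join the pairs one at a time. When treating a pair $(u,v)$, delete from $G[K]$ the paths found so far and the vertices of the other pairs. By induction, at most $30\ell^2h\le\delta/(100\ell)$ vertices are deleted, each of weight at most $1$. Let $b_i$ be the weight of the ball of radius $i$ around $u$ in what remains. Then $b_1\ge\delta/8-\delta/200\ge\delta/10$. As long as $b_i\le x/2$, applying~\eqref{eq:expand} to this ball gives
\[
b_{i+1}\ge\bigl(1+\tfrac1{3\ell}\bigr)b_i-\tfrac{\delta}{100\ell}\ge\bigl(1+\tfrac1{5\ell}\bigr)b_i .
\]
So the weight doubles every $5\ell$ steps. Since $2^{\ell+3}\delta/10>2d\delta\ge x/2$, the ball of radius $1+5\ell(\ell+3)\le13\ell^2$ has weight more than $x/2$. The same holds for $v$. The two balls intersect, which gives a $u$--$v$ path with at most $30\ell^2$ vertices.
\end{proof}

\subsection{Details of the algorithm}\label{ssec:details}

Give every bundle weight $1/\kappa$. The bodies containing any one vertex then have weight at most $1$. We first treat a single class.

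\begin{lemma}\label{lem:class}
Consider a $c$-family of weight $\nu>0$ whose set $F$ of key edges has $\im(F)\le d$. Let $I$ be the union of its inner sets and $W$ the union of its bodies. In polynomial time one can route $\Omega\bigl(\nu/(d(c+1)\log^3 2d)\bigr)$ pairs on vertex-disjoint paths in $G[W]$ that together use at most $(c+1)\nu$ vertices outside $I$.
\end{lemma}
\begin{proof}
Let $\delta=\nu/(2d)$, $\ell=\lceil\log4d\rceil$, and $h=\lfloor\delta/(3000\ell^3)\rfloor$. If $h=0$, route one pair inside $I$. Assume $h\ge1$. We will route at least $h/(49(c+1))$ pairs.

\smallskip\noindent\textbf{Finding a dense set.}
For $e\in F$, let $y(e)$ be the weight of the bundles with key edge $e$. Let $K_0$ be the set of ends of edges in $F$, and put $\pi(v)=\sum_{e\ni v}y(e)\le1$. Then $\pi(K_0)=2\nu=4d\delta$.

The Motzkin--Straus theorem~\cite{MS} states that in a graph with independence number at most $d$ and nonnegative vertex weights $y$ of total $\nu$, the sum of $y(a)y(b)$ over ordered pairs of equal or adjacent vertices is at least $\nu^2/d$. Apply it to the graph on $F$ in which touching edges are adjacent. Every ordered pair $e,e'$ of equal or touching edges contributes at least $y(e)y(e')$ to $Q(K_0)$. Hence $Q(K_0)\ge\nu^2/d=\varphi(\pi(K_0))$, and $K_0$ is dense.

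We run the rest of the proof with a dense set $K$, initially $K_0$. If Lemma~\ref{lem:link} returns a smaller dense set, we start again with that set. By~\eqref{eq:dense}, the bundles whose key edge meets $K$ have weight at least $\delta/8\ge h$.

\smallskip\noindent\textbf{Limiting the vertices outside $I$.}
Define a digraph $H$ on $W\times\{0,\dots,c\}$. For every ordered pair $u,v$ of adjacent vertices of $W$, it has the arcs $(u,i)\to(v,i)$ if $v\in I$, and the arcs $(u,i)\to(v,i+1)$ with $i<c$ if $v\notin I$. The terminals are placed in layer $0$, and the target set is $K\times\{0,\dots,c\}$.

Take a bundle whose key edge meets $K$. It contains a path $P$ in $G[I]$ joining a pair $(s,t)$. Its body contains a path from $s$ to $K$ with at most $c$ vertices outside $I$, which lifts to a directed path from $(s,0)$. This lift and the copy of $P$ in layer $0$ form a fork. Give the fork the weight of the bundle, and apply Lemma~\ref{lem:fork}.

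In outcome (b), the copy of $P$ in $Y_i$ lies entirely in $L_i$. Otherwise, walking along it from its two ends would reveal two distinct outlets. So we obtain at least $h/7$ disjoint paths inside $I$, and we are done.

In outcome (a), keep $\lceil h/7\rceil\le h$ of the pairs and project their directed paths to walks in $G$. Each walk has at most $c$ vertices outside $I$. So the set $W'$ of all vertices on these walks satisfies $|W'\setminus I|\le2ch$.

\smallskip\noindent\textbf{Removing the congestion.}
Replace each edge of $G[W']$ by two opposite arcs. For each kept pair, the vertices of its two walks form a fork for the target set $K\cap W'$. A vertex lies in at most $c+1$ of these forks, since it has $c+1$ copies in $H$. Give each fork weight $1/(c+1)$, and apply Lemma~\ref{lem:fork} to the kept pairs. Either outcome involves at least $h/(49(c+1))$ pairs.

In outcome (b), follow a path in $Y_i$ from either terminal toward $K$. It reaches the unique outlet of $L_i$ before leaving $L_i$. Hence the pair can be joined in $G[L_i]$, and these paths are disjoint.

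In outcome (a), cut each of the disjoint paths at its first vertex in $K$. Then join the two resulting ends of each pair by Lemma~\ref{lem:link}.

In both cases at most $2ch+30\ell^2h\le(c+1)\nu$ vertices outside $I$ are used.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flat}]
Select each class independently with probability $1/(2c+2)$. Keep a bundle if its class is selected and none of its extra vertices lies in an inner set of another selected class. A vertex is inner for at most one class, so a bundle is kept with probability at least $1/(4c+4)$. By the method of conditional expectations, we can find a selection that keeps weight at least $m/(4\kappa(c+1))$. The body of a kept bundle avoids the inner sets of all other selected classes.

Process the selected classes in any order. If the remaining bundles of the current class have weight $\nu>0$, apply Lemma~\ref{lem:class} to them. Then delete every bundle of a later class whose body meets one of the new paths. This keeps all the paths disjoint. Such a body can meet the new paths only outside the inner sets of the current class, so the deleted weight is at most $(c+1)\nu$.

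The values $\nu$ therefore sum to at least $m/(4\kappa(c+1)(c+2))$. Adding up the guarantees of Lemma~\ref{lem:class} proves the proposition.
\end{proof}

\section{Other Width Parameters and a Lower Bound}\label{sec:other}

\textbf{From tree decompositions to branch decompositions.}
Take a rooted tree decomposition with bags $\beta(t)$. Attach each vertex $v$ as a new leaf with bag $\{v\}$ to a node whose bag contains $v$. Duplicate nodes until each has at most two children and the root has one, and remove the nodes with no vertex of $G$ below them. This is a branch decomposition.

Every edge $uv$ crossing $t$ has an end in $\beta(t)$. Indeed, before the removals, the nodes whose bags contain $u$ or $v$ form a subtree that has nodes both inside and outside the subtree of $t$, so it contains $t$. An induced matching crossing $t$ thus gives an independent set of the same size in $\beta(t)$. This recovers the known fact that sim-width is at most the tree-independence number~\cite{BKR}, and hence at most treewidth plus one.

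\begin{proof}[Proof of Corollary~\ref{cor:classes}]
By Theorem~\ref{thm:main}, it suffices to compute a branch decomposition of bounded sim-width in polynomial time. For cocomparability graphs, one of sim-width at most $1$ is constructed in~\cite{KKST}. For a class of bounded clique-width, a decomposition of bounded rank-width is computed in~\cite{OS}, and an induced matching across a cut is no larger than the rank of the cut. For a class of bounded tree-independence number, a tree decomposition whose bags have bounded independence number is computed in~\cite{DFGKM}, and we convert it as above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tw}]
For \edp, subdivide each edge by a vertex of the same capacity and give the original vertices capacity $k$. The width becomes at most $\max\{r,2\}$, so it suffices to treat \ndp.

Convert the decomposition as above and apply the reduction of Sect.~\ref{sec:prelim}. Give the bag $\{v\}$ to every node of the binary tree that replaces the leaf $v$. Each edge crossing $t$ then has an end that is a copy of a vertex of $\beta(t)$. Let $\rho_t(F)$ be the number of vertices of $\beta(t)$ that have a copy incident with an edge of $F$. The copies of a vertex form a clique, so non-touching edges are never incident with copies of the same vertex. Hence $\rho$ is a gauge of width $r+1$. It can be evaluated in polynomial time, and the proof of Theorem~\ref{thm:main} applies with this gauge.
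\end{proof}

\noindent\textbf{Lower bound.}
We recall the node version of the grid example of~\cite{GVY}. In the $r\times r$ grid with unit capacities, let $s_i=(1,i)$ and $t_i=(r,r+1-i)$ for $1\le i\le r$. Any two pairs alternate on the outer face, so only one pair can be routed.

For pair $i$, go down column $i$ to row $i$, along that row to column $r+1-i$, and then down to $t_i$. Every vertex lies on at most three of these paths, so the relaxation has value at least $r/3$. The grid has treewidth at most $r$, and thus sim-width at most $r+1$. The gap on graphs of sim-width at most $w$ is therefore $\Omega(w)$.

\begin{thebibliography}{99}

\bibitem{BKR}
B.~Bergougnoux, T.~Korhonen, and I.~Razgon.
New width parameters for independent set: one-sided-mim-width and neighbor-depth.
In \emph{Proc.\ WG}, 2023. arXiv:2302.10643.

\bibitem{CKS06}
C.~Chekuri, S.~Khanna, and F.~B. Shepherd.
An $O(\sqrt n)$ approximation and integrality gap for disjoint paths and unsplittable flow.
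\emph{Theory of Computing}, 2:137--146, 2006.

\bibitem{CKS09}
C.~Chekuri, S.~Khanna, and F.~B. Shepherd.
A note on multiflows and treewidth.
\emph{Algorithmica}, 54:400--412, 2009.

\bibitem{CNS}
C.~Chekuri, G.~Naves, and F.~B. Shepherd.
Maximum edge-disjoint paths in $k$-sums of graphs.
In \emph{Proc.\ ICALP}, 2013. arXiv:1303.4897.

\bibitem{DFGKM}
C.~Dallard, F.~V. Fomin, P.~A. Golovach, T.~Korhonen, and M.~Milani\v{c}.
Computing tree decompositions with small independence number.
In \emph{Proc.\ ICALP}, 2024.

\bibitem{EMPR}
A.~Ene, M.~Mnich, M.~Pilipczuk, and A.~Risteski.
On routing disjoint paths in bounded treewidth graphs.
In \emph{Proc.\ SWAT}, 15:1--15:15, 2016. arXiv:1512.01829.

\bibitem{GVY}
N.~Garg, V.~V. Vazirani, and M.~Yannakakis.
Primal-dual approximation algorithms for integral flow and multicut in trees.
\emph{Algorithmica}, 18:3--20, 1997.

\bibitem{GW}
F.~Gurski and E.~Wanke.
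Vertex disjoint paths on clique-width bounded graphs.
\emph{Theoret.\ Comput.\ Sci.}, 359:188--199, 2006.

\bibitem{KKST}
D.~Y. Kang, O.~Kwon, T.~J.~F. Str{\o}mme, and J.~A. Telle.
A width parameter useful for chordal and co-comparability graphs.
\emph{Theoret.\ Comput.\ Sci.}, 704:1--17, 2017. arXiv:1606.08087.

\bibitem{KS}
S.~G. Kolliopoulos and C.~Stein.
Approximating disjoint-path problems using packing integer programs.
\emph{Math.\ Program.}, 99:63--87, 2004.

\bibitem{KoSz}
J.~Koml\'os and E.~Szemer\'edi.
Topological cliques in graphs II.
\emph{Combin.\ Probab.\ Comput.}, 5:79--90, 1996.

\bibitem{MS}
T.~S. Motzkin and E.~G. Straus.
Maxima for graphs and a new proof of a theorem of Tur\'an.
\emph{Canad.\ J.\ Math.}, 17:533--540, 1965.

\bibitem{NS}
S.~Natarajan and A.~P. Sprague.
Disjoint paths in circular arc graphs.
\emph{Nordic J.\ Comput.}, 3:256--270, 1996.

\bibitem{OS}
S.~Oum and P.~Seymour.
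Approximating clique-width and branch-width.
\emph{J.\ Combin.\ Theory Ser.\ B}, 96:514--528, 2006.

\end{thebibliography}

\end{document}
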